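\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

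\title{Positive sectional curvature on Eschenburg's\\ fake quaternionic flag manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $12$--dimensional biquotient $\Delta Sp(1)\backslash Sp(3)/Sp(1)^2$ carries a Riemannian metric of positive sectional curvature. This manifold is $3$--connected and has the homology, but not the homotopy type, of Wallach's quaternionic flag manifold.
\end{abstract}

\section*{Introduction}

A metric of nonnegative sectional curvature is called quasi-positive if all planes at some point are positively curved, and almost positive if this holds on an open dense set. The central question about these conditions is when they can be improved to positive curvature.

When Petersen and Wilhelm \cite{PW1} found their almost positively curved metric on the unit tangent bundle of $S^4$, they listed two earlier test cases for this question. These were the Gromoll--Meyer sphere \cite{GM} and Eschenburg's fake quaternionic flag manifold (see \cite{E1}, \cite{E2}). Wilking \cite{Wi} later found many more almost positively curved manifolds. Some of them are not simply connected and are barred from positive curvature by Synge's theorem.

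Positive curvature on the Gromoll--Meyer sphere was proposed in \cite{PW2}, and there are now constructions in \cite{Ou}, \cite{GFL} and \cite{HLY}. Following the work of Brendle and Hung \cite{BH} on $S^2\times S^2$, positive curvature has also been found on several products, among them $S^n\times S^n$ for $2\le n\le7$, $S^4\times\mathbb CP^3$ and $\HH P^2\times\HH P^2$ (\cite{LP}, \cite{LWX}, \cite{LXZ}). For Eschenburg's manifold, as far as we know, nothing stronger than almost positive curvature has been available (cf \cite{Wi}). We settle this case.

Let $G=Sp(3)$, let $\Delta=\{qI\mid q\in Sp(1)\}$, and let $H=\{\diag(q_1,q_2,1)\}\cong Sp(1)^2$. The group $\Delta\times H$ acts on $G$ by $g\mapsto qgh^{-1}$. The action is free, as one sees from the third column of $g$. Eschenburg's manifold is the quotient
\[
M^{12}=\Delta\backslash G/H .
\]

\begin{thm}\label{main}
$M^{12}$ admits metrics of positive sectional curvature. They can be chosen to have the following properties.
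\begin{itemize}
\item[\bf(i)] They are invariant under an effective action of $SO(3)$.
\item[\bf(ii)] They converge smoothly to a metric $g_0$ for which $M^{12}$ is the base of a Riemannian submersion from a compact Lie group with a biinvariant metric.
\end{itemize}
\end{thm}

The other closed simply connected $12$--manifolds of positive curvature known to us are $S^{12}$, $\mathbb CP^6$, $\HH P^3$, $S^6\times S^6$ and Wallach's flag manifold $W^{12}=Sp(3)/Sp(1)^3$ \cite{Wa}. Only the last has the Betti numbers of $M^{12}$, and the first Pontryagin class distinguishes the two.

\begin{cor}\label{top}
There is a closed $3$--connected manifold of positive sectional curvature that has the homology of $W^{12}$ and is not homotopy equivalent to $W^{12}$.
\end{cor}

\begin{rem}
We have not been able to treat the two examples of \cite{PW1}, the unit tangent bundle of $S^4$ and its circle quotient, in the same way.
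\end{rem}

The metric $g_0$ comes from Cheeger deformations \cite{Ch} on both sides of $G$, as in \cite{Wi}. Its planes of zero curvature form four families, which lie over four disjoint compact subsets of $M^{12}$. Near each of these sets we add to the inverse metric $\ep$ times a quadratic expression in the Killing fields of the left action of $G$. A different expression is used near each set. On two of the families this already produces positive curvature of order $\ep^2$. On the other two, our lower bound for the $\ep^2$ term is positive only on average along the flats of $g_0$, and a second perturbation, of size $\ep^2$, redistributes it.

The scheme of minimizing a second variation transversally to the zero planes is that of \cite{BH}, and we describe planes by covectors as in \cite{LP}. The use of motion along flats to pass positivity from one zero plane to another appears in \cite{FW}, \cite{DHL} and \cite{LWX}. The cubic form on which our computations rest is due to Huizenga and Tapp \cite{HT}.

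In section 1 we define $g_0$. In section 2 we expand the curvature of a left invariant metric near a biinvariant one. In section 3 we find the zero curvatures of $g_0$, and in section 4 we study their infinitesimal variations. In section 5 we give the four first order perturbations. Theorem \ref{main} is proved in section 6 and Corollary \ref{top} in section 7.

\section{Cheeger's method}

We regard $\HH^3$ as a right $\HH$--module of columns with inner product $\re(x^*y)$ and standard basis $e_1,e_2,e_3$. On $\fg=\mathfrak{sp}(3)$ we use $\la A,B\ra=\frac12\re\tr(A^*B)$. Here $\tr A=A_{11}+A_{22}+A_{33}$, so $A\in\fg$ is orthogonal to the Lie algebra of $\Delta$ exactly when $\tr A=0$. We write $\hat A$ for the upper left $2\times2$ block of $A$.

Let $K=Sp(2)\times Sp(1)$ and $K'=Sp(1)\times Sp(2)$ be the two block diagonal subgroups, and let
\[
\fg=\fk\oplus\fp=\fk'\oplus\fp'
\]
be the corresponding orthogonal splittings. Subscripts denote components, and $P_\fk$ is the projection onto $\fk$. We identify $A\in\fp$ isometrically with the column $(A_{13},A_{23})\in\HH^2$. For $B\in\fk$ and $x,y\in\fp$ we then have
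\begin{equation}\label{rankone}
[B,x]=\hat Bx-xB_{33},\qquad |[x,y]|^2=|x\wedge y|^2+3|\im x^*y|^2\ge|x\wedge y|^2 .
\end{equation}
The same inequality holds in $\fp'$ and in the off-diagonal part of $\mathfrak{sp}(2)$.

For covectors $\alpha,\beta$ with dual vectors $\alpha^\sharp,\beta^\sharp$ put
$\curv(\alpha,\beta)=\la R(\alpha^\sharp,\beta^\sharp)\beta^\sharp,\alpha^\sharp\ra$.
A submersion $\pi$ is Riemannian when $\pi^*$ preserves the lengths of covectors. In that case $\curv(\alpha,\beta)\ge\curv(\pi^*\alpha,\pi^*\beta)$ by O'Neill's formula \cite{ON}.

For $\alpha\in T^*_gG$ define $\alpha^l,\alpha^r\in\fg$ by $\alpha(Ag)=\la\alpha^l,A\ra$ and $\alpha(gA)=\la\alpha^r,A\ra$. Thus $\alpha^l=\Ad_g\alpha^r$. We identify covectors on $M=M^{12}$ with their pull backs to $G$. These are the covectors with
\[
\tr\alpha^l=0,\qquad \alpha^r\perp\fh .
\]
Let $S$ be a self-adjoint endomorphism of $\fg$ that commutes with $\Ad_\Delta$. For small $t>0$ the formula
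\begin{equation}\label{metric}
\|\alpha\|^2=|\alpha^r|^2+|\alpha^r_{\fk'}|^2+|\alpha^l|^2+t\la S\alpha^l,\alpha^l\ra
\end{equation}
defines a $(\Delta\times H)$--invariant metric on $G$, and hence a metric $g_S$ on $M$.

For a positive definite $\Psi$, let $\kappa_\Psi(X,Y)$ denote the unnormalized curvature of the left invariant metric $\la\Psi^{-1}\cdot,\cdot\ra$ on the pair $\Psi X,\Psi Y$.

\begin{prop}\label{doubling}
The curvature of $g_S$ satisfies
\[
\curv(\alpha,\beta)\ge\tfrac14|[\alpha^r,\beta^r]|^2+\tfrac14|[\alpha^r_{\fk'},\beta^r_{\fk'}]|^2+\kappa_{I+tS}(\alpha^l,\beta^l).
\]
\end{prop}

\begin{proof}
Give the first factor of $G\times G\times K'$ the right invariant metric $\la(I+tS)^{-1}\cdot,\cdot\ra$, and give the other two the biinvariant metric $\la\cdot,\cdot\ra$. Multiplication $G\times G\times K'\to G$ is then a Riemannian submersion onto \eqref{metric}. Inversion identifies the first factor with the corresponding left invariant metric.
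\end{proof}

Fix parameters $\delta\in(0,1)$ and $\gamma\in[0,1]$, and set
\begin{equation}\label{S0}
TA=\diag\big((1+\gamma)A_{11},\ A_{22},\ -\tfrac12A_{33}\big),\qquad S_0=P_\fk+\delta T,\qquad g_0=g_{S_0}.
\end{equation}
The weight $-\frac12$ is needed in Proposition \ref{third}, and $\gamma>0$ is needed in section 6. The parameters will be chosen small in the order $\delta,\gamma,t,\ep$. The letters $c$ and $C$ denote positive constants. Until section 6 they are independent of all four parameters.

Write $S_0=\delta T'+S'$, where $T'A=\diag((1+\gamma)A_{11},A_{22},0)$. Both $T'|_\fh$ and $S'|_\fk$ are positive scalars on each simple ideal.

\begin{prop}\label{flats}
\mbox{}
\begin{itemize}
\item[\bf(i)] We have $\kappa_{I+tS_0}\ge0$, and $g_0$ has nonnegative curvature. If $\curv(\alpha,\beta)=0$ for $g_0$, then
\begin{equation}\label{brackets}
[\alpha^r,\beta^r]=[\alpha^r_{\fk'},\beta^r_{\fk'}]=[\alpha^l_\fk,\beta^l_\fk]=[\alpha^l_\fh,\beta^l_\fh]=0 .
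\end{equation}
\item[\bf(ii)] Let $\alpha,\beta$ be independent covectors of $M$ at $g$ that satisfy \eqref{brackets}, and put $\omega=s_1\alpha+s_2\beta$. Then
\begin{equation}\label{flat}
(s_1,s_2)\longmapsto\exp(t\delta T'\omega^l)\,\exp(tS'\omega^l)\,\exp(2\omega^l)\,g\,\exp(\omega^r_{\fk'})
\end{equation}
projects to an affinely parametrized totally geodesic flat in $(M,g_0)$, with initial tangent vectors $\alpha^\sharp,\beta^\sharp$.
\item[\bf(iii)] For a symmetric $2$--tensor $h$, the derivative at $\tau=0$ of $\curv(\alpha,\beta)$ along $g_0+\tau h$ is, in these coordinates,
\[
L(h)=\partial_1\partial_2h_{12}-\tfrac12\partial_1^2h_{22}-\tfrac12\partial_2^2h_{11}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Give $H\times K\times G\times K'$ the biinvariant metric whose inverse is $(t\delta T',tS',2I,I)$. Multiplication followed by the projection to $M$ is a Riemannian submersion onto $g_0$. In the same way the right invariant metric with inverse $I+tS_0$ is a quotient of a biinvariant metric on $H\times K\times G$. This proves (i).

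Under \eqref{brackets} the horizontal lifts of $\alpha^\sharp,\beta^\sharp$ at $(1,1,g,1)$ commute. They are therefore tangent to a flat, whose image is \eqref{flat}. At a point $(d,k,g',k')$ of this flat, its coordinate fields are dual to the pull backs of the covectors with left components $\Ad_{dk}\alpha^l$ and $\Ad_{dk}\beta^l$. These are again covectors of $M$. Indeed $\Ad_{dk}$ does not change the diagonal entries of $\alpha^l$ and $\beta^l$, and $\Ad_{k'}$ does not change $\alpha^r_{\fk'}$ and $\beta^r_{\fk'}$. So the flat is horizontal and (ii) follows (cf \cite{Ta}).

Since $\curv$ has a minimum at $(\alpha,\beta)$, its variation may be computed on the fixed vectors $\partial_1,\partial_2$. By the Gauss equation it is the variation of the intrinsic curvature of the flat, which is $L(h)$.
\end{proof}

\section{The curvature of a left invariant metric}

In this section $\fg$ may be any compact Lie algebra with an invariant inner product. For $S$ self-adjoint and $X,Y\in\fg$ put
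\[
E=[X,Y],\qquad A=[X,SY],\qquad B=[SX,Y],\qquad D=[SX,SY]-S(A+B-SE),
\]
and define the following cubic polynomial in $S$:
\begin{equation}\label{Gamma}
\Gamma_S(X,Y)=\la A,SA\ra+\la A,SB\ra+\la B,SB\ra-\la A+B,[SX,SY]\ra-\la[SX,X],S[SY,Y]\ra .
\end{equation}
The next formula is from \cite{HT}, where the sign of $S$ is reversed.

\begin{prop}\label{expansion}
There is a polynomial $\tilde\Gamma_S(X,Y)$, equal to $\Gamma_S(X,Y)$ when $E=0$, such that
\begin{multline*}
\kappa_{I+tS}(X,Y)=\tfrac14|E|^2+\tfrac34t\la E,SE\ra+t^2\big(\tfrac34|SE|^2-\tfrac32\la E,D\ra\big)\\
+t^3\tilde\Gamma_S(X,Y)-\tfrac34t^4\la D,(I+tS)^{-1}D\ra .
\end{multline*}
\end{prop}

\begin{proof}
Put $\Psi=I+tS$ and $W=[\Psi X,\Psi Y]$. The curvature formula for left invariant metrics \cite{Pu} reads
\[
\kappa_\Psi=\la E+\tfrac t2(A+B),W\ra-\tfrac34\la W,\Psi^{-1}W\ra+\tfrac{t^2}4\la A-B,\Psi(A-B)\ra-t^2\la[SX,X],\Psi[SY,Y]\ra .
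\]
Substitute $W=\Psi\big(E+t(A+B-SE)\big)+t^2D$ and collect powers of $t$. For the $t^2$ term use the Jacobi identity in the form
\begin{equation}\label{jacobi}
\la[SX,X],[SY,Y]\ra=\la[SX,SY],E\ra-\la A,B\ra .\qedhere
\end{equation}
\end{proof}

We will use two rules. First, if $\mathfrak l$ is a subalgebra and $S=P_{\mathfrak l}SP_{\mathfrak l}$, then only $\mathfrak l$--components enter \eqref{Gamma}, so
\begin{equation}\label{support}
\Gamma_S(X,Y)=\Gamma_S(X_{\mathfrak l},Y_{\mathfrak l}).
\end{equation}
Second, expanding \eqref{Gamma} and using \eqref{jacobi} gives
\begin{equation}\label{shift}
\Gamma_{I+S}(X,Y)=|E|^2+3\la E,SE\ra+3\la E,S(A+B)-[SX,SY]\ra+\Gamma_S(X,Y).
\end{equation}

We apply them to $S_0$. Let $F=[X_\fk,Y_\fk]$, and let $F'$ be the diagonal matrix with entries $[X_{ll},Y_{ll}]$. Then
\[
\Gamma_{S_0}(X,Y)=|F|^2+3\delta\la F,TF\ra+3\delta^2\la F,T^2F'\ra+\delta^3\la F',T^3F'\ra .
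\]
Since $F'_{33}=F_{33}$, it follows that
\begin{equation}\label{chain}
\Gamma_{S_0}(X,Y)\ge(1-C\delta)\,|[X_\fk,Y_\fk]|^2+\tfrac12\delta^3\,|[X_\fh,Y_\fh]|^2 .
\end{equation}

All of our perturbations are evaluated by means of the following proposition. A linear map $N:\fk\to\fp$ is extended by zero on $\fp$, and $N^*$ is its adjoint.

\begin{prop}\label{second}
Let $\fg=\fk\oplus\fp$ be a symmetric pair. Let $Z\in\fk$ and $X\in\fg$ commute, and let $N:\fk\to\fp$ be linear.
\begin{itemize}
\item[\bf(i)] The function $S\mapsto\Gamma_S(X,Z)$ and its differential vanish at $P_\fk$. If $U$ is a self-adjoint endomorphism of $\fk$, the quadratic Taylor term in the direction $U+N+N^*$ is
\[
|[X_\fp,NZ]|^2-\big|[X_\fk,NZ]-[Z,NX]\big|^2+\big\la[X_\fk,X_\fp],\,[UZ,NZ]-N[UZ,Z]\big\ra .
\]
\item[\bf(ii)] Let $(X_s,Z_s)$ be a smooth curve of commuting pairs through $(X,Z)$, with $Z_s$ in the adjoint orbit of $Z$ and initial velocity $(\dot X,\dot Z)$. Up to terms of third order in $(s,\ep)$,
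\[
\Gamma_{P_\fk+\ep(N+N^*)}(X_s,Z_s)=\big|[X_\fp,\ep NZ-s\dot Z_\fp]\big|^2-\ep^2\big|[X_\fk,NZ]-[Z,NX]\big|^2 .
\]
\end{itemize}
\end{prop}

\begin{proof}
Put $x=X_\fp$, $a=\ad X_\fk$ and $b=\ad Z$. Then $ab=ba$ and $bx=bax=0$. By \eqref{shift} we may replace $S=P_\fk+\Sigma$ by $-P_\fp+\Sigma$. This operator sends $Z$ to $\Sigma Z$ and $X$ to $-x+\Sigma X$, so $A=[X,\Sigma Z]$ and $B=-b\Sigma X$. The only candidate for a linear term in \eqref{Gamma} is $-\la ax,b\Sigma Z\ra$, which is zero. The quadratic term is
\[
-|A_\fp|^2-\la A_\fp,B_\fp\ra-|B_\fp|^2+\la A+B,[x,\Sigma Z]\ra+\big\la\Sigma ax-[\Sigma X,X]_\fp,\,b\Sigma Z\big\ra .
\]
Now let $\Sigma=U+N+N^*$, $n=NZ$, $\nu=NX$, $a'=\ad(UX_\fk)$ and $b'=\ad(UZ)$. Then
\[
A_\fp=an-b'x,\qquad A_\fk=aUZ+[x,n],\qquad B_\fp=-b\nu,\qquad B_\fk=-b(UX_\fk+N^*x).
\]
The terms quadratic in $U$ are $-|b'x|^2+|b'x|^2=0$. The two terms containing $N^*x$ cancel, because $b$ commutes with $\ad x$. The remaining terms quadratic in $N$ are
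\[
-|an|^2+\la an,b\nu\ra-|b\nu|^2+|[x,n]|^2+\la a\nu,bn\ra=|[x,n]|^2-|an-b\nu|^2 .
\]
The mixed terms add up to
\[
\la an,b'x\ra+\la ab'x-b'ax-ba'x,\,n\ra-\la a'x,bn\ra+\la ax,NbUZ\ra=\la ax,\,b'n-N[UZ,Z]\ra .
\]
This proves (i).

For (ii), write $(X_s,Z_s)=\Ad_{\exp\xi_s}(X^0_s,Z^0_s)$ with $\xi_s\in\fp$, $\xi_0=0$ and $Z^0_s\in\fk$. Move the conjugation onto the operator. To first order this replaces $\ep N$ by $\ep N-s\,\ad\dot\xi|_\fk$. Apply (i) to $(X^0_s,Z^0_s)$, and note that $[\dot\xi,Z]=\dot Z_\fp$ and $a[\dot\xi,Z]=b[\dot\xi,X_\fk]$.
\end{proof}

For $n\in\fp$ write $n=n^++n^-$, with $n^+$ in the kernel and $n^-$ in the image of $\ad Z$. Then $X_\fp$ lies in the kernel, $\dot Z_\fp$ lies in the image, and $\ad X_\fp$ preserves both subspaces of $\fg$. Hence, with $n=NZ$,
\begin{equation}\label{split}
\big|[X_\fp,\ep n-\dot Z_\fp]\big|^2=\ep^2|[X_\fp,n^+]|^2+\big|[X_\fp,\ep n^--\dot Z_\fp]\big|^2 .
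\end{equation}
The first summand is independent of the variation of the plane. It is the source of the new positive curvature.

\section{Zero curvatures of $(M,g_0)$}

Let $\cO$ be the set of planes in $\fg$ spanned by matrices $X_0,Y_0$ with
\begin{equation}\label{orbit}
X_0=uvu^*,\qquad Y_0u=0,\qquad Y_0^2=-(I-uu^*),
\end{equation}
where $u\in\HH^3$ and $v\in\im\HH$ are unit vectors. This is a single $\Ad_G$--orbit in the Grassmannian of planes in $\fg$, and its planes are abelian. We regard $\kappa_\Psi$ and the terms of its expansion as functions of planes by evaluating them on bases with $|X\wedge Y|^2=\frac12$, such as \eqref{orbit}.

\begin{prop}\label{right}
There is a constant $c_0>0$ such that for every plane $\sigma\subset\fh^\perp$ with such a basis $X,Y$,
\[
\tfrac14|[X,Y]|^2+\tfrac14|[X_{\fk'},Y_{\fk'}]|^2\ge c_0\dist(\sigma,\cO)^2 .
\]
If the left side is zero, then $\sigma$ has the form \eqref{orbit} with $u=e_3$.
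\end{prop}

\begin{proof}
An element of $\fk'\cap\fh^\perp$ is given by its entries $a$ and $p$ in positions $(2,3)$ and $(3,3)$. Suppose that $(a,p)$ and $(a',p')$ commute. The $(2,2)$ entry of the bracket shows that $a$ and $a'$ are dependent over $\RR$, so we may assume $a'=0$. The other entries give $ap'=0$ and $[p,p']=0$. Thus the two elements are dependent. By compactness, $|[\,\cdot\,,\cdot\,]|\ge c\,|\cdot\wedge\cdot|$ on $\fk'\cap\fh^\perp$.

Let $\eta^2$ be the left side of the asserted inequality. We may assume that $\eta$ is small. Since $[X,Y]_{\fk'}=[X_{\fk'},Y_{\fk'}]+[X_{\fp'},Y_{\fp'}]$, both $|X_{\fk'}\wedge Y_{\fk'}|$ and $|X_{\fp'}\wedge Y_{\fp'}|$ are at most $C\eta$. Consideration of the principal angles between $\sigma$ and $\fk'$ shows that $\sigma$ is within $C\eta$ of a plane spanned by unit vectors $X_1\in\fk'\cap\fh^\perp$ and $Y_1\in\fp'$.

Put $y=Y_1e_1$, a unit vector in $e_2\HH+e_3\HH$. Then $|X_1y|=|[X_1,Y_1]|\le C\eta$. So $X_1$ is within $C\eta$ of $(I-yy^*)X_1(I-yy^*)$. This matrix is a multiple of some $uvu^*$ with $u\perp e_1\HH+y\HH$, and together with $Y_1$ it spans a plane of $\cO$. If $\eta=0$, it equals $X_1$, and the vanishing of its $(2,2)$ entry gives $u\in e_3\HH$.
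\end{proof}

Let $\cG$ be the Grassmannian of planes in $\{A\in\fg\mid\tr A=0\}$. If $\alpha,\beta$ span a zero curvature plane of $g_0$ at $g$, then $\sigma=\operatorname{span}(\alpha^l,\beta^l)$ lies in $\cO\cap\cG$, and the vector $u$ in \eqref{orbit} may be taken to be the third column of $g$. The projections of $\sigma$ to $\fk$ and to $\fh$ are abelian. We now list all planes with these properties.

For $q\in\HH$ write $q=q^\parallel+q^\perp$, with $q^\parallel\in\operatorname{span}(1,j)$ and $q^\perp\in\operatorname{span}(i,k)$.

\begin{prop}\label{zeros}
A plane in $\cO\cap\cG$ has abelian projections to $\fk$ and $\fh$ exactly when, up to $\Ad_\Delta$, it has a basis $X,Z$ of one of the following four types. In each case $Z\in\fk$.
\begin{itemize}
\item[$\cZ_1$:] $Z=uiu^*$ and $X=wy\in\fp$, where $u=\frac1{\sqrt2}(1,j,0)$, $w=\frac1{\sqrt2}(1,-j,0)$, and $y$ is a unit quaternion.
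\item[$\cZ_2$:] $X=uiu^*$ and $Z=\diag(z_1,z_2,z_3)$, where $|u_l|^2=\frac13$, $z_l=u_liu_l^{-1}$, and $z_1+z_2+z_3=0$.
\item[$\cZ_3$:] $X=uiu^*$ with $u=(\sqrt3\,k\zeta,\ \zeta,\ \frac1{\sqrt3})$, $\zeta\in\mathbb C$, $|\zeta|^2=\frac16$, and
\begin{equation}\label{Z3}
Z=\frac12\begin{pmatrix}-i&\sqrt3\,j&0\\ \sqrt3\,j&-i&0\\0&0&2i\end{pmatrix}.
\end{equation}
\item[$\cZ_4$:] The image of $\cZ_3$ under the exchange of $e_1$ and $e_2$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{rankone}, the projection of the plane to $\fk$ is abelian exactly when some nonzero combination $aX_0+bY_0$ lies in $\fk$. If $|a|\ne|b|$, squaring this matrix shows that $u\in e_3\HH$ or $u_3=0$. The first alternative contradicts $\tr X_0=0$.

Suppose that $u_3=0$. Then $\tr X_0=0$ allows us to normalize $u$ as in $\cZ_1$, with $v=i$. We record that
\begin{equation}\label{traces}
\tr(uqu^*)=\tr(wqw^*)=q^\parallel,\qquad \tr(wqu^*)=q^\perp .
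\end{equation}
Put $x=w^*Y_0w$ and $x'=(Y_0)_{33}$. Then $|x|=|x'|$ by \eqref{orbit}, and $x^\parallel+x'=\tr Y_0=0$. So $x\in\RR j$. The entry $(Y_0)_{11}=x/2$ must commute with $(X_0)_{11}=i/2$. Hence $x=x'=0$, and we obtain $\cZ_1$.

Suppose that $u_3\ne0$. Put $X=X_0$ and choose the sign so that $Z=X_0\pm Y_0\in\fk$. Normalize so that $u_3>0$ and $v=i$. Then $Z^2=-I$, $Zu=ui$ and $Z_{33}=i$. Moreover $Z_{11}+Z_{22}=-i$, and $\lambda=|Z_{11}|=|Z_{22}|$ satisfies $\lambda^2+|Z_{12}|^2=1$. The matrix $W=X-u_3^2Z$ has $W_{33}=0$, so $W_{11}=-W_{22}$. This quaternion commutes with both $Z_{11}$ and $Z_{22}$.

If $Z_{11}$ and $Z_{22}$ are independent, it follows that $W_{11}=W_{22}=0$. Then $|u_1|^2=|u_2|^2=\lambda u_3^2$ and $Z_{11}u_1=\lambda u_1i$. The first row of $Zu=ui$ gives $|Z_{12}|=1-\lambda$. Therefore $\lambda=1$, and we obtain $\cZ_2$.

Otherwise $Z_{11}=Z_{22}=-i/2$, and $Z_{12}$ anticommutes with $i$. After conjugating by an element of $\Delta$, $Z$ is the matrix \eqref{Z3}. The solutions of $Zu=ui$ have
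\[
(u_1,u_2)=(\zeta_1+\sqrt3\,k\zeta_2,\ \zeta_2+\sqrt3\,k\zeta_1),\qquad\zeta_1,\zeta_2\in\mathbb C,
\]
and for these
\begin{equation}\label{diagX}
X_{11}=(|\zeta_1|^2-3|\zeta_2|^2)\,i+2\sqrt3\,\zeta_1\bar\zeta_2\,j,\qquad
X_{22}=(|\zeta_2|^2-3|\zeta_1|^2)\,i+2\sqrt3\,\zeta_2\bar\zeta_1\,j .
\end{equation}
These entries commute with $i$ exactly when $\zeta_1\zeta_2=0$. The conditions $\tr X=0$ and $|u|=1$ then give $\cZ_3$ or $\cZ_4$. The converse can be read off from the same computations.
\end{proof}

From now on $\cZ_m$ denotes the full $\Ad_\Delta$--invariant family of planes. Each is a compact submanifold of $\cG$. On the four families the triple $(|u_1|^2,|u_2|^2,|u_3|^2)$ takes the distinct values
\begin{equation}\label{places}
(\tfrac12,\tfrac12,0),\qquad(\tfrac13,\tfrac13,\tfrac13),\qquad(\tfrac12,\tfrac16,\tfrac13),\qquad(\tfrac16,\tfrac12,\tfrac13).
\end{equation}

We will need two $\Ad_\Delta$--invariant functions. On $\cZ_1$ put
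\begin{equation}\label{r}
r=|y^\perp|^2=1-2|\re X|^2,
\end{equation}
where $\re X\in\RR^2$ is the real part of the column $X\in\HH^2$. On $\cZ_2$ the entry $X_{12}=z_1u_1\bar u_2=u_1\bar u_2z_2$ has length $\frac13$. It lies in the real plane $\{x\in\HH\mid z_1x=xz_2\}$, as does the unit quaternion $z_1+z_2$. Let $\theta$ be the angle between them. Then
\begin{equation}\label{theta}
\cos\theta=6\re(u_1\bar u_2).
\end{equation}

\section{Variations of the zero planes}

Let $\sigma=\operatorname{span}(X,Z)\in\cZ_m$. By a \emph{variation} of $\sigma$ we mean a vector $V\in T_\sigma\cO\cap T_\sigma\cG$. It is given by
\[
(\dot X,\dot Z)=([\xi,X],[\xi,Z]),\qquad\xi\in\fg,\qquad\tr\dot X=\tr\dot Z=0 .
\]
We call $V$ \emph{trivial} if it is tangent to $\cZ_m$. We write $\|V\|$ for the length of its component normal to $\cZ_m$.

The derivative of $[X_\fk,Z_\fk]$ along $V$ is $-[X_\fp,\dot Z_\fp]$. Since $\dot Z_\fp\perp X_\fp$, its length is comparable to $|\dot Z_\fp|$ by \eqref{rankone}. If $\dot Z_\fp=[\xi_\fp,Z]$ vanishes, then $V$ is the velocity of the curve
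\begin{equation}\label{curve}
(X_s,Z_s)=\Ad_{\exp(s\xi_\fk)\exp(s\xi_\fp)}(X,Z),\qquad\text{along which }Z_s\in\fk .
\end{equation}

\begin{prop}\label{variations}
\mbox{}
\begin{itemize}
\item[\bf(i)] If $\dot Z_\fp=0$ and the derivative of $[X_\fh,Z_\fh]$ along $V$ is zero, then $V$ is trivial.
\item[\bf(ii)] On $\cZ_1$ every variation satisfies $r\|V\|^2\le C|\dot Z_\fp|^2$.
\item[\bf(iii)] On $\cZ_3$, if $\dot Z_\fp=0$, then after subtracting a variation induced by $\Delta$ we have $\dot Z\in\RR\cdot\diag(j,-j,0)$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{The family $\cZ_1$.} We have $\dot Z_\fk=u\dot vu^*+wqu^*-u\bar qw^*$, with $\dot v\in\operatorname{span}(j,k)$ and $q\in\HH$. By \eqref{traces} the trace condition is $\dot v^\parallel+2q^\perp=0$. This leaves three dimensions, which is the dimension of the $\Delta$--orbit of $Z$. Modulo a trivial variation we may therefore assume that $\dot Z_\fk=0$ and $\dot u=e_3b$, where $|b|=|\dot Z_\fp|$.

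Differentiate \eqref{orbit} and discard a trivial variation of $y$. This gives
\[
\dot X=wxw^*-e_3\,\bar yxy\,e_3^*+wpu^*-u\bar pw^*,\qquad p=-yb,\quad x\in\im\HH .
\]
The trace condition is $\bar yxy=x^\parallel+2p^\perp$. Comparing lengths, we find $|x^\perp|=2|p^\perp|\le2|b|$. Consequently
\[
2\sqrt r\,|x^\parallel|=|\bar yx^\parallel y-x^\parallel|=|2p^\perp-\bar yx^\perp y|\le4|b| .
\]
This proves (ii). If $b=0$, then $x\in\RR j$, and the derivative of $[X_{11},Z_{11}]$ is $\frac14[x,i]$. This proves (i) on $\cZ_1$.

\emph{The family $\cZ_2$.} Assume the hypotheses of (i). Modulo $\Delta$ we have $\dot Z_{33}=0$. Then $\dot Z_{11}=-\dot Z_{22}$ is orthogonal to $z_1$ and $z_2$, and a rotation about $z_3$ removes it. So the diagonal of $\dot Z$ is zero. The derivatives of all three commutators $[X_{ll},Z_{ll}]$ vanish, the third because it is an entry of $[X_\fk,Z_\fk]$. Hence $\dot X_{ll}=\lambda_lz_l$, where $\lambda_l$ is the derivative of $|u_l|^2$.

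We have $\sum\lambda_lz_l=0$ and $\sum\lambda_l=0$, so all $\lambda_l$ vanish. Thus $\dot u_l\in\RR\,u_li$. The derivative of the first row of $Zu=ui$ now reads $\dot Z_{12}u_2=0$. So $\dot Z=0$, and $V$ is trivial.

\emph{The family $\cZ_3$.} Let $\dot Z_\fp=0$. Modulo $\Delta$ we have $\dot Z_{33}=0$. The equations $\tr\dot Z=0$ and $Z\dot Z+\dot ZZ=0$ then leave three dimensions for the upper block of $\dot Z$, spanned by
\[
\begin{pmatrix}0&k\\k&0\end{pmatrix},\qquad
\begin{pmatrix}j&0\\0&-j\end{pmatrix},\qquad
\begin{pmatrix}k&-\sqrt3\\\sqrt3&-k\end{pmatrix}.
\]
Up to scale the first is induced by $\xi=iI$, and the second by the real rotation $\xi_0=e_1e_2^*-e_2e_1^*$. Both of these motions preserve the trace conditions.

The matrix $kI$ anticommutes with $Z$. Differentiating $Zu=ui$ therefore gives
\[
\la ku,\dot Zu\ra=-2\la kui,\dot u\ra=\la\tr\dot X,k\ra=0 .
\]
The left side vanishes on the first two matrices and equals $8|\zeta|^2$ on the third. So the third does not occur, which proves (iii).

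Modulo $\Delta$, then, $V$ is $a$ times the variation induced by $\xi_0$, plus a variation that fixes $Z$. For the latter, \eqref{diagX} and the trace condition give $\dot\zeta_1\bar\zeta=bi$ with $b$ real. On $\cZ_3$ we have
\begin{equation}\label{entries}
X_{11}=-\tfrac12i,\qquad X_{22}=\tfrac16i,\qquad X_{33}=\tfrac13i,\qquad X_{12}=X_{21}=\tfrac{\sqrt3}6j .
\end{equation}
The derivative of $[X_{11},Z_{11}]$ is therefore
\[
-\tfrac12[\,i,\ \dot Z_{11}-\dot X_{11}]=-\tfrac12\big[\,i,\ \tfrac2{\sqrt3}\,aj-2\sqrt3\,bk\big].
\]
If it vanishes, then $a=b=0$. The conditions $\tr X=0$ and $|u|=1$ then allow only the phases of $\zeta$ and $u_3$ to vary, so $V$ is trivial. The case of $\cZ_4$ follows by symmetry.
\end{proof}

\section{The first order perturbations}

Define $N_1,N_3:\fk\to\fp=\HH^2$ by
\[
N_1A=\tfrac1{\sqrt2}\big(A_{11}-A_{22},\ -2\im A_{21}\big),\qquad
N_3A=\big(5A_{11}+3A_{22},\ -2\re A_{12}\big).
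\]
Let $N_4$ be the conjugate of $N_3$ by the exchange of $e_1$ and $e_2$. Let $N_2A$ be the matrix with $A_{11}+A_{22}$ in positions $(1,2)$ and $(2,1)$, and zeros elsewhere. Put
\[
S_m=N_m+N_m^*\quad(m=1,3,4),\qquad S_2=\delta(N_2+N_2^*).
\]
All four operators commute with $\Ad_\Delta$.

\begin{prop}\label{critical}
For $\sigma\in\cZ_m$ the function $\Gamma_{S_0+\ep S_m}$ on $\cO\times\RR$ vanishes at $(\sigma,0)$, and so does its differential.
\end{prop}

\begin{proof}
At $\ep=0$ this follows from the formula preceding \eqref{chain}. It remains to see that $\Gamma_{S_0+\ep S_m}(\sigma)$ is even in $\ep$.

For $m=1$ conjugate by $\diag(1,1,-1)$, for $m=3$ by $\diag(-i,i,i)$, and for $m=4$ by $\diag(i,-i,i)$. In each case the conjugation preserves $\sigma$ and $S_0$ and changes the sign of $S_m$.

For $m=2$, by \eqref{support} only the blocks $\hat X,\hat Z$ matter. Their span is preserved by $\diag(1,-1)$, because $\hat X-\frac13\hat Z$ is off-diagonal. This conjugation again preserves $S_0$ and changes the sign of $S_2$.
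\end{proof}

Let $Q_m(V,\ep)$ denote the quadratic Taylor term of this function at $(\sigma,0)$. It is unchanged when a trivial variation is added to $V$, and it is a polynomial in $\delta$ and $\gamma$. We call a continuous function $\mu$ on $\cZ_m$ a \emph{lower bound for $Q_m$} if, for every $\sigma\in\cZ_m$ and every variation $V$ of $\sigma$,
\[
Q_m(V,\ep)>\mu(\sigma)\,\ep^2\qquad\text{whenever }\|V\|^2+\ep^2>0 .
\]

Let $Q^0_m$ be the value of $Q_m$ at $\delta=0$. From \eqref{chain}, Proposition \ref{variations}(i) and compactness we get
\begin{equation}\label{hessian}
Q_m(V,0)\ge Q^0_m(V,0)-C\delta|\dot Z_\fp|^2+c\delta^3\|V\|^2 .
\end{equation}
In the next three propositions $\gamma=0$.

For a smooth function $f$ of one variable, define $\ddot f$ on $\cZ_1$ by
\begin{equation}\label{fddot}
\ddot f(\sigma)=\frac{d^2}{ds^2}\Big|_{s=0}f\big(1-2\,|\re\Ad_{\exp(2sTZ)}X|^2\big).
\end{equation}

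\begin{prop}\label{first}
For small $\delta$ there are a lower bound $\mu_1$ for $Q_1$ and a smooth function $f$ such that $\mu_1+\ddot f>0$ on $\cZ_1$.
\end{prop}

\begin{proof}
Here $X_\fk=0$, and $N_1Z=wi$ commutes with $Z$. By Proposition \ref{second}(ii), \eqref{split} and \eqref{rankone},
\[
Q^0_1(V,\ep)=Q_1^0(V,0)+\ep^2|[wy,wi]|^2\ge|\dot Z_\fp|^2+(1-r)\,\ep^2 .
\]
By \eqref{hessian} and Proposition \ref{variations}(ii) it follows that, for small $\delta$,
\[
Q_1(V,\ep)\ge c(\delta^3+r)\|V\|^2-C\delta|\ep|\,\|V\|+(1-r-C\delta)\,\ep^2 .
\]
So for a suitable constant $C_1$ we have the lower bound
\[
\mu_1=1-r-C_1\delta-\frac{C_1\delta^2}{\delta^3+r}.
\]

Let $\psi$ be the even function with $\psi(0)=0$ and $\psi''(\rho)=\delta^2/(\delta^3+\rho^2)$. For $\rho\ge0$ we have $\rho\psi''\le\psi'\le2\delta^{1/2}$. Hence the function $y^\perp\mapsto\psi(|y^\perp|)$ on the plane has Hessian at least $\delta^2/(\delta^3+r)$, and gradient of length at most $2\delta^{1/2}$. Put
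\[
f(r)=C_1\psi(\sqrt r)-\tfrac14r .
\]
This is smooth for $r\ge0$, and we extend it smoothly to $\RR$.

Since $2TZ=\diag(i,-i,0)$, the motion in \eqref{fddot} is $y(s)=e^{is}y$. Thus $y(s)^\perp=\cos s\,y^\perp+\sin s\,iy^\parallel$, and
\[
\ddot f\ge C_1(1-r)\frac{\delta^2}{\delta^3+r}-2C_1\delta^{1/2}-\tfrac12+r .
\]
Therefore $\mu_1+\ddot f\ge\frac12-C_1(\delta+\delta^2+2\delta^{1/2})$, which is positive for small $\delta$.
\end{proof}

\begin{prop}\label{secondfamily}
For small $\delta$ the function $\mu_2=\frac1{36}\delta^3(1-2\cos2\theta)$ is a lower bound for $Q_2$.
\end{prop}

\begin{proof}
We have $S_0+\ep S_2=P_\fk+\delta T_\ep$, where $T_\ep=T+\ep(N_2+N_2^*)$ is supported on $\fk$. Let $Q'$ be the quadratic Taylor term of $\Gamma_{T_\ep}(X_\fk,Z_\fk)$. By \eqref{support} and \eqref{shift},
\[
\delta^{-3}Q_2(V,\ep)\ge c\,\delta^{-3}|\dot Z_\fp|^2+Q'(V,\ep)-C\delta(\|V\|^2+\ep^2).
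\]
By compactness it suffices to show that $Q'(V,\ep)>\frac1{36}(1-2\cos2\theta)\ep^2$ when $\dot Z_\fp=0$ and $\|V\|^2+\ep^2>0$.

In that case use the curve \eqref{curve}. Along it the $\fk$--components commute, so the ideal $\mathfrak{sp}(1)\subset\fk$ contributes nothing. On the ideal $\mathfrak{sp}(2)$ the operator $T$ is the projection onto $\fh$. We may therefore apply Proposition \ref{second}(ii) to the symmetric pair $(\mathfrak{sp}(2),\fh)$ and the blocks $\hat X_s,\hat Z_s$.

The matrix $N_2Z$ has entry $z_1+z_2$ and commutes with $Z$. Also $X_\fh=\frac13Z_\fh$, so the negative term in Proposition \ref{second}(ii) is zero. By \eqref{split},
\[
Q'(V,\ep)\ge Q'(V,0)+\ep^2|X_{12}\wedge(z_1+z_2)|^2=Q'(V,0)+\tfrac1{18}(1-\cos2\theta)\,\ep^2 .
\]
Finally, $Q'(V,0)$ is the squared length of the derivative of $[X_\fh,Z_\fh]$. By Proposition \ref{variations}(i) it is positive unless $V$ is trivial.
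\end{proof}

\begin{prop}\label{third}
For small $\delta$ the forms $Q_3$ and $Q_4$ have positive constant lower bounds $\mu_3$ and $\mu_4$.
\end{prop}

\begin{proof}
By symmetry we need only consider $Q_3$. Let $x=(i,0)\in\fp$. By \eqref{Z3} and \eqref{entries} we have $n=N_3Z=-4x$ and $N_3X=-2x$, while
\[
[Z,x]=\big(\tfrac32,\ -\tfrac{\sqrt3}2k\big),\qquad [X_\fk,x]=\big(\tfrac56,\ -\tfrac{\sqrt3}6k\big).
\]
Hence
\[
\big|[X_\fk,N_3Z]-[Z,N_3X]\big|^2=\big|\big(-\tfrac13,\ -\tfrac1{\sqrt3}k\big)\big|^2=\tfrac49 .
\]
Since $Z^2=-I$, we have $|n^-|^2=\frac14|[Z,n]|^2=12$, and so $|n^+|^2=4$. Also $X_\fp=\frac1{\sqrt3}(u_1i,u_2i)$ has squared length $\frac29$ and is orthogonal to $n$, hence to $n^+$. Proposition \ref{second}(ii) and \eqref{split} give
\begin{equation}\label{Q30}
Q_3^0(V,\ep)\ge\tfrac29|\ep n^--\dot Z_\fp|^2+\big(\tfrac89-\tfrac49\big)\ep^2\ge c\,(|\dot Z_\fp|^2+\ep^2).
\end{equation}

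Let $\ell(V)$ be the coefficient of $\delta\ep$ in $Q_3(V,\ep)$. We claim that $\ell(V)=0$ when $\dot Z_\fp=0$. By Proposition \ref{second}(i), $\ell(V)$ is then the derivative along \eqref{curve} of
\[
\la[X_\fk,X_\fp],\Lambda(Z)\ra,\qquad\Lambda(Z)=[TZ,N_3Z]-N_3[TZ,Z].
\]
For any $Z\in\fk$, with $q=5Z_{11}+3Z_{22}$,
\[
\Lambda(Z)=\Big(Z_{11}q+\tfrac12qZ_{33},\ \ -2\big(Z_{22}+\tfrac12Z_{33}\big)\re Z_{12}-2\la Z_{11}-Z_{22},Z_{12}\ra\Big).
\]
This vanishes at \eqref{Z3}, because of the weight $-\frac12$ in $T$. So $\ell(V)$ depends only on $\dot Z$, and by Proposition \ref{variations}(iii) it is enough to consider $\dot Z=\diag(j,-j,0)$. The derivative of $\Lambda$ in this direction is $(2k,-2\sqrt3)$. On the other hand
\[
[X_\fk,X_\fp]=-\tfrac1{3\sqrt3}\,(\sqrt3\,k\zeta,\ \zeta).
\]
These two vectors are orthogonal, which proves the claim.

The constant in the resulting estimate $|\ell(V)|\le C|\dot Z_\fp|$ can be taken uniform on $\cZ_3$, but we will need only the following consequence, which we check directly. The proof of Proposition \ref{variations}(iii) uses the equations $\tr\dot Z=0$, $Z\dot Z+\dot ZZ=0$ and $\la ku,\dot Zu\ra=0$. For an arbitrary variation the first two hold for $\dot Z_\fk$, and the third holds for $\dot Z_\fk$ up to $C|\dot Z_\fp|$. Hence, modulo $\Delta$, $\dot Z$ is within $C|\dot Z_\fp|$ of $\RR\cdot\diag(j,-j,0)$. The computation above did not use the trace conditions, so $\ell$, as a linear function on all of $T_\sigma\cO$, depends only on $\dot Z$ and vanishes on that line. Thus $|\ell(V)|\le C|\dot Z_\fp|$.

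Together with \eqref{hessian} and \eqref{Q30} this gives
\[
Q_3(V,\ep)\ge(c-C\delta)(|\dot Z_\fp|^2+\ep^2)+c\delta^3\|V\|^2-C\delta^2|\ep|\,\|V\| .
\]
For small $\delta$ the last term is absorbed by the others.
\end{proof}

\section{Positive curvature on $M^{12}$}

Fix $\delta$ so that Propositions \ref{first}, \ref{secondfamily} and \ref{third} hold. The families $\cZ_m$ and their variations do not depend on $\gamma$, while $Q_m$ and $\ddot f$ depend continuously on it. The conclusions of the three propositions are strict inequalities on compact sets. We may therefore fix $\gamma>0$ for which they still hold, with the same $\mu_m$ and $f$.

We first pass from the cubic form to the curvature. On $\cG\times\RR$, for small $\ep$, put
\[
F_m(\sigma,\ep)=c_0\dist(\sigma,\cO)^2+\kappa_{I+t(S_0+\ep S_m)}(\sigma).
\]
By Propositions \ref{doubling} and \ref{right}, the metric $g_{S_0+\ep S_m}$ satisfies
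\begin{equation}\label{lower}
\curv(\alpha,\beta)\ge F_m(\operatorname{span}(\alpha^l,\beta^l),\ep)\qquad\text{when }|\alpha^l\wedge\beta^l|^2=\tfrac12 .
\end{equation}

\begin{prop}\label{local}
If $t>0$ is small enough, then for every $m$ and every $\sigma_0\in\cZ_m$ the inequality
\[
F_m(\sigma,\ep)\ge t^3\mu_m(\sigma_0)\,\ep^2
\]
holds in a neighborhood of $(\sigma_0,0)$ in $\cG\times\RR$.
\end{prop}

\begin{proof}
At $(\sigma_0,0)$ we have $E=0$ and $\Gamma=0$. Since $\kappa_{I+tS_0}\ge0$, Proposition \ref{expansion} shows that $D=0$ there, and that $\sigma_0$ is a zero and a minimum of $\kappa_{I+tS_0}$ for every $t>0$. With Proposition \ref{critical} it follows that each term of the expansion vanishes to second order along $\cZ_m\times\{0\}$.

Let $V\in T_{\sigma_0}\cG$ be normal to $\cZ_m$, and let $\rho(V)$ be its distance from $T_{\sigma_0}\cO$. The derivative of $E$ along $V$ is at most $C\rho(V)$. So the quadratic Taylor term of $F_m$ is, for small $t$, at least
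\[
\tfrac12c_0\,\rho(V)^2+t^3\big(\tilde Q_m(V,\ep)-Ct(|V|^2+\ep^2)\big).
\]
Here $\tilde Q_m$ is the quadratic term of $\tilde\Gamma$. It is independent of $t$ and equals $Q_m$ when $\rho(V)=0$.

Consider the compact set of all $(\sigma_0,V,\ep)$ with $|V|^2+\ep^2=1$. On it, $\tilde Q_m-\mu_m\ep^2$ is positive wherever $\rho=0$. Hence for small $t$ the displayed expression exceeds $t^3\mu_m\ep^2$ on the whole set. Taylor's theorem in a tubular neighborhood of $\cZ_m\times\{0\}$ completes the proof.
\end{proof}

Fix such a $t$. The functions $|g_{l3}|^2$ on $G$ descend to $M$. Let $\Omega_1,\dots,\Omega_4\subset M$ be the disjoint compact sets on which they take the values \eqref{places}. By section 3, every zero curvature plane of $g_0$ has \emph{type $m$} for some $m$. This means that it lies over $\Omega_m$ and that $\sigma=\operatorname{span}(\alpha^l,\beta^l)\in\cZ_m$. We continue to normalize bases by $|\alpha^l\wedge\beta^l|^2=\frac12$.

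\begin{prop}\label{corrector}
For each $m$ there is a smooth symmetric tensor $h_m$ on $M$ such that
\[
t^3\mu_m+L(h_m)>0
\]
on all zero curvature planes of type $m$.
\end{prop}

\begin{proof}
For $m=3,4$ take $h_m=0$.

\emph{The case $m=2$.} By \eqref{theta}, $\cos2\theta$ extends to the smooth function $72\,(\re g_{13}\bar g_{23})^2-1$ on $M$. In \eqref{flat} take $\alpha^l=Z$ and $\beta^l=X-\frac13Z$. All the exponential factors except the first multiply $(g_{13},g_{23})$ on the right by a unit quaternion. The first factor is $\exp(t\delta s_1T'Z)$, and it multiplies $u_1\bar u_2$ on the left by $\exp(t\delta\gamma s_1z_1)$.

So along the flat the oriented angle $\theta$ is independent of $s_2$, and it is linear in $s_1$ with slope $\pm t\delta\gamma\neq0$. Hence
\[
L(\cos2\theta\cdot g_0)=2(t\delta\gamma)^2\|\beta\|^2\cos2\theta .
\]
The number $\|\beta\|^2$ is the same for all of these planes. A constant multiple $h_2$ of $\cos2\theta\cdot g_0$ therefore gives $t^3\mu_2+L(h_2)=t^3\delta^3/36$.

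\emph{The case $m=1$.} Take $\alpha^l=Z$ and $\beta^l=X$. The flat \eqref{flat} is then
\[
\exp(t\delta s_1TZ)\,\exp\big((3+t)s_1Z+2s_2X\big)\,g .
\]
The first column of $g$ is orthogonal to $u\HH$, and $(\beta^r)_{11}=0$. Up to a right scalar this column is therefore $e_3\cos\phi+wy\sin\phi$ for some angle $\phi$. Along the flat, $\phi$ is replaced by $\phi+2s_2$ and $X=wy$ by $\Ad_{\exp(t\delta s_1TZ)}X$.

The function $\cos^2\phi=|g_{31}|^2$ is smooth on $M$. Every smooth, even, $\pi$--periodic function of $\phi$ thus defines a smooth function on $M$. On the open set $0<|g_{31}|<1$ the tensor $d\phi^2$ is also well defined and smooth, and so is the function
\[
\bar r=1-2|\re p|^2/|p|^2,\qquad p=(g_{11}\bar g_{31},\ g_{21}\bar g_{31}).
\]
Along the flat, $\bar r=1-2|\re\Ad_{\exp(t\delta s_1TZ)}X|^2$.

Let $\chi(\phi)\in[0,1]$ be smooth, even and $\pi$--periodic, and zero near the multiples of $\pi/2$. Let $a$ be the mean value of $1-\chi$, and let $b=\max|\ddot f|$. By \eqref{fddot},
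\[
L\big(-2t\delta^{-2}\chi(\phi)f(\bar r)\,d\phi^2\big)=t^3\chi\ddot f .
\]
For a smooth, even, $\pi$--periodic function $q$ we have $L(q(\phi)g_0)=-2\|\alpha\|^2q''(\phi)$. The number $\|\alpha\|^2$ is the same for all planes of type $1$. So we can choose $q$ with
\[
L(q(\phi)g_0)=t^3b\,(1-\chi-a).
\]
The sum $h_1$ of these two tensors satisfies $L(h_1)\ge t^3(\ddot f-ab)$. It remains to choose $\chi$ so that $ab<\min(\mu_1+\ddot f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose smooth functions $\chi_1,\dots,\chi_4$ of $(|g_{13}|^2,|g_{23}|^2,|g_{33}|^2)$ with disjoint supports, such that $\chi_m=1$ near $\Omega_m$. Let $g'_\ep$ be the metric on $M$ given by \eqref{metric} with
\[
S=S_0+\ep\sum_m\chi_mS_m ,
\]
and put
\[
g_\ep=g'_\ep+\ep^2\sum_m\chi_mh_m .
\]
We claim that $g_\ep$ has positive sectional curvature for all sufficiently small $\ep\ne0$.

If not, there are nonzero $\ep_n\to0$ and normalized pairs of covectors $\alpha_n,\beta_n$ with $\curv_{g_{\ep_n}}(\alpha_n,\beta_n)\le0$. We may assume that their lifts to $G$ converge. The limit spans a zero curvature plane of $g_0$, of some type $m$, with corresponding plane $\sigma_0\in\cZ_m$.

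Near $\Omega_m$ we have $g_\ep=g_{S_0+\ep S_m}+\ep^2h_m$. So \eqref{lower} and Proposition \ref{local} give
\[
\curv_{g_{\ep_n}}(\alpha_n,\beta_n)\ge\ep_n^2\big(t^3\mu_m(\sigma_0)+L(h_m)+o(1)\big),
\]
where $L(h_m)$ is evaluated on the limit plane. This contradicts Proposition \ref{corrector} and proves the claim.

Property (ii) follows from the proof of Proposition \ref{flats}. Every function and tensor used above is invariant under right multiplication by $\diag(1,1,q)$, $q\in Sp(1)$. This action on $M$ is nontrivial, and $q=-1$ acts trivially. This gives (i).
\end{proof}

\section{Topological computations}

The topology of $M^{12}$ is known (see \cite{E2}; cf \cite{Si}). We include the short computation that gives Corollary \ref{top}.

\begin{prop}
$M^{12}$ is $3$--connected and has the integral homology of $W^{12}$. It is not homotopy equivalent to $W^{12}$.
\end{prop}

\begin{proof}
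Taking the third column exhibits $M$ as a bundle over $\Delta\backslash S^{11}=\HH P^2$ with fiber $Sp(2)/Sp(1)^2=S^4$. The manifold $W^{12}$ is also an $S^4$--bundle over $\HH P^2$. This gives the first assertion.

Let $x,y_1,y_2\in H^4(B(\Delta\times H);\mathbb Z)$ be the squares of the standard weights of the three factors. In the fibration $G\to M\to B(\Delta\times H)$ a generator of $H^3(G;\mathbb Z)$ transgresses to $3x-y_1-y_2$ \cite{E2}. So $H^4(M;\mathbb Z)$ has basis $x,y_1$, and $y_1+y_2=3x$.

The sum of $TM$ and the adjoint bundle of $G\to M$ is the bundle associated with the adjoint action of $\Delta$ on $\fg$. This representation consists of six copies of $\mathfrak{sp}(1)$ and three trivial summands. Hence
\[
p_1(M)=24x-4(x+y_1+y_2)=8x .
\]
The same computation for $W^{12}$ gives the relation $y_1+y_2+y_3=0$ and $p_1=-4(y_1+y_2+y_3)=0$. By Wu's theorem the reduction of $p_1$ mod $3$ is a homotopy invariant \cite[\S19]{MS}. It is nonzero for $M^{12}$ and zero for $W^{12}$.
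\end{proof}

\end{document}
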